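\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sphere}{\mathbb S^2}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\dd}{\mathsf d}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[Random sources in an unknown medium]{Stochastic inverse source problem in an unknown medium: stable recovery through an arbitrarily small aperture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the Helmholtz equation in $\R^3$ with a white-noise source, when both the medium and the source strength are unknown.
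The medium is smooth and may be anisotropic, with caustics and trapped rays.
Under an explicit generic condition on the strength, we prove that the far-field covariance in an arbitrarily small set of directions determines the travel-time metric and the normalized strength up to a change of variables, with H\"older stability of every exponent less than one.
For an isotropic speed $c$ and strength $\mu$, it suffices that $c^2\mu$ be a Morse function, and no change of variables occurs.
One noisy experiment at frequencies between $K$ and $2K$ recovers both unknowns with mean-square error $O(K^{-3+\varepsilon})$.
The exponent $3$ cannot be improved even if a single scalar is unknown.
The main step is a rigidity theorem: the values of an unknown function along a narrow pencil of unknown geodesics determine the function and the metric.
\end{abstract}
\maketitle

\section{Introduction}
Random sources in tissue, in the Earth or in the Sun are observed through a medium that is itself poorly known, and usually from one side only.
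The medium distorts the image of the sources, and it is often the main object of interest.
In this paper, we show that the distortion determines the medium.
Noise recorded in any open set of directions gives a stable reconstruction of an arbitrary smooth wave speed, together with the strength of the sources.

\subsection{Problem formulation}
Fix $R>0$.
Let $A(x)$ be a smooth, real, symmetric, positive definite matrix and let $m(x)$ be a smooth positive function on $\R^3$, with $A=I$ and $m=1$ for $|x|\ge R$.
For $k>0$, consider
\begin{equation}\label{eq:pde}
\nabla\cdot(A\nabla u)+k^2mu=f+\sqrt\mu\,\dot W,
\qquad \lim_{r\to\infty}r(\partial_ru-iku)=0.
\end{equation}
Here $W$ is real spatial white noise, the same at all frequencies.
The mean $f\in L^2$ and the smooth strength $\mu\ge0$ are supported in $\overline B_{2R}$.
The travel-time metric and the normalized strength are
\[
g=mA^{-1},\qquad a=\mu/m.
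\]
The medium is \emph{isotropic} if $A=I$.
In that case $m=c^{-2}$, $g=c^{-2}dx^2$ and $a=c^2\mu$, where $c$ is the wave speed.
A set of triples $(A,m,\mu)$ is \emph{bounded} if it is bounded in every $C^j$ norm and $A,m$ are uniformly positive.

Let $U(\theta,k)$ be the far-field pattern of $u$, and put $X(k\theta)=-\sqrt{2/\pi}\,U(\theta,k)$.
Fix any nonempty open set $\Gamma\subset\sphere$, the aperture, and for $K\ge1$ set
\[
\Sigma_K=\{k\theta:\ K<k<2K,\ \theta\in\Gamma\}\subset\R^3.
\]
We denote by $\CC_K$ the covariance operator of $X$ on $L^2(\Sigma_K)$.
The inverse problem is to recover $g$ and $a$ from $\CC_K$, or from finitely many noisy samples of $X|_{\Sigma_K}$.
None of $A,m,f,\mu$ is known.

\subsection{Previous work}
Bao, Chen and Li~\cite{BCL} reconstructed the statistics of a white-noise source from multifrequency data, and Mickan and Hohage~\cite{MH} proved H\"older-logarithmic stability for an inverse random source problem.
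Our starting point is the paper of Qiu, Xu and Zhao~\cite{QXZ}, where the speed is isotropic, nontrapping and known, and all directions are observed.
They identify the covariance with a compressed multiplication operator and deduce stability estimates.
Their reconstruction of $\mu$ from $N$ experiments has a mean-square sampling error bounded by $CK^3/N$.
The recovery of a local strength from one realization goes back to~\cite{LPS}; see also~\cite{CHL}.
Pseudodifferential descriptions of noise correlations appear in~\cite{CdV}.

Less is known when the medium is unknown.
In~\cite{LLM} an unknown potential is recovered with the help of incident waves.
Uniqueness for a nontrapping metric is proved in~\cite{HLOS} from a wave driven by space-time white noise and observed for infinite time.
M\"uller and Hohage~\cite{MuH} determine a potential from covariances on two surrounding surfaces, using exterior sources of known covariance.
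Fei and Garnier~\cite{FG} estimate a constant background speed from noise.
Even with controlled sources, H\"older stability for a smooth metric is known under conditions on the rays, such as simplicity or a convex foliation~\cite{SU,SUV}, while the estimates for general metrics are of logarithmic type~\cite{BKL}.

The closest geometric results are those of de Hoop, Holman, Iversen, Lassas and Ursin~\cite{dH1,dH2}, who recover a metric along rays from the wave fronts of individual interior point sources.
White noise does not separate into such wave fronts.
Our argument instead makes precise, for this problem, the semblance principle of seismic velocity analysis: images formed from different directions should agree~\cite{SdHS}.

In this work, we first show that $\CC_K$ determines the values of $a$ along the rays that reach the aperture, as a function of travel time.
Only rays of bounded length are involved, so trapping plays no role.
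We then prove that these values determine $(g,a)$ with almost Lipschitz stability (Theorems~\ref{thm:cov} and~\ref{thm:ray}).
For anisotropic media, the proof rests on an explicit formula for the metric in terms of Poisson brackets of the data.
For isotropic media, it rests on an overdetermined system satisfied by the Hessian of $a$.
Finally, we construct an estimator with an almost parametric rate, already for $N=1$ (Theorem~\ref{thm:sampling}).
To our knowledge, these are the first H\"older estimates for an arbitrary smooth metric from waves observed in an arbitrarily small aperture.
In exchange, we assume more about the source than~\cite{QXZ}: its strength must be smooth and nondegenerate throughout the inhomogeneity.
We do not recover $f$, nor, in the anisotropic case, the common scalar factor of $A$, $m$ and $\mu$.

Section~\ref{sec:forward} relates the covariance to the rays.
Section~\ref{sec:stability} proves the stability estimates, and Section~\ref{sec:sampling} treats finitely many experiments.
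Section~\ref{sec:conclusion} concludes.
The appendix discusses the hypotheses on the strength.

\section{Forward problem and high-frequency representation}\label{sec:forward}
\subsection{The far-field transform}
On $L^2(\R^3)$, consider the self-adjoint operators
\[
Pv=-m^{-1/2}\nabla\cdot\big(A\nabla(m^{-1/2}v)\big),\qquad P_0=-\Delta.
\]
For compactly supported $v\in L^2$, let $(\FF v)(k\theta)$ be $\sqrt{2/\pi}$ times the far-field pattern of $(P-k^2-i0)^{-1}v$ at $\theta$.
For $P_0$ this is the unitary Fourier transform $\FF_0$.
By Rellich's lemma and unique continuation, $P$ has no eigenvalues.
The eigenfunction expansion~\cite[Theorem~4.20]{DZ} then says that $\FF$ extends to $L^2(\R^3)$ with
\begin{equation}\label{eq:spectral}
\FF^*\FF=I,\qquad \FF\phi(P)=\phi(|\xi|^2)\FF
\end{equation}
for bounded Borel functions $\phi$.
This requires no condition on the rays; see~\cite[Section~2.2]{QXZ} for the normalization.

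Since $(P-k^2)(m^{1/2}u)=-m^{-1/2}f-\sqrt a\,\dot W$, the far field of the mild solution of~\eqref{eq:pde} is $X=\FF(m^{-1/2}f+\sqrt a\,\dot W)$.
The white-noise isometry gives, as in~\cite[Lemma~2.5]{QXZ},
\begin{equation}\label{eq:cov}
\|\E X\|_{L^2}\le C\|f\|_{L^2},\qquad
\CC_K=\mathbf1_{\Sigma_K}\FF a\FF^*\mathbf1_{\Sigma_K}.
\end{equation}
We recall the standard relation between $\FF$ and the wave operator.

\begin{lemma}\label{lem:wave}
The strong limit $\Omega=\lim_{t\to+\infty}e^{itP}e^{-itP_0}$ exists and equals $\FF^*\FF_0$.
\end{lemma}
\begin{proof}
For $v\in C_c^\infty$, the function $(P-P_0)e^{-itP_0}v$ is supported in $\overline B_R$ and has $L^2$ norm $O((1+t)^{-3/2})$.
Hence the limit exists, and
\[
\Omega v=v+i\int_0^\infty e^{itP}(P-P_0)e^{-itP_0}v\,dt.
\]
Let $w=i\int_0^\infty e^{itk^2}e^{-itP_0}v\,dt=(P_0-k^2-i0)^{-1}v$.
By~\eqref{eq:spectral},
\[
(\FF\Omega v)(k\theta)=\FF\big(v+(P-P_0)w\big)(k\theta)=\FF\big((P-k^2)w\big)(k\theta).
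\]
Since $w$ is outgoing, the right side is $\sqrt{2/\pi}$ times the far field of $w$, which is $(\FF_0v)(k\theta)$.
Thus $\FF\Omega=\FF_0$, and we apply $\FF^*$.
\end{proof}

\subsection{Rays and brightness}
Let $\Phi_s$ be the Hamiltonian flow of $\frac12|\xi|_g^2$.
For $y\in\R^3$ and $\eta\ne0$, set
\[
\omega(y,\eta)=\Phi_{-s}(y+s\eta,\eta),
\]
which does not depend on $s$ when $s$ is large.
The map $\omega$ is an injective, homogeneous canonical transformation onto an open subset of $T^*\R^3$.
It pulls back $\xi\cdot dx$ to $\eta\cdot dy$, and $|\xi|_g$ to $|\eta|$.
Let $E(y,\eta)\in\R^3$ be the base point of $\omega(y,\eta)$.
Then $E$ is a submersion, even at caustics, and is homogeneous of degree zero in $\eta$.
For $\theta\in\sphere$, the curve
\[
\gamma_{y,\theta}(s)=E(y-s\theta,\theta)
\]
is the unit-speed geodesic of $g$ that equals $y-s\theta$ for large negative $s$.
We define the \emph{brightness} by
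\begin{equation}\label{eq:brightness}
F=a\circ E.
\end{equation}
Thus $F(y,\theta)$ is the strength at the point that appears to lie at $y$ when seen from the direction $\theta$.
For a bounded set of triples, all derivatives of $E$ and $F$ are uniformly bounded on compact sets.

\subsection{The covariance determines the brightness}
\begin{proposition}\label{prop:test}
Fix a bounded set of triples, a compact set $\mathcal K\subset\R^3\times\Gamma$ and an integer $M\ge1$.
There are $l$ and $C$ with the following property.
For $K\ge1$ and real smooth $\beta$ supported in $\mathcal K$, there is a self-adjoint operator $T=T_K(\beta)$ on $L^2(\Sigma_K)$, independent of the triple, such that
\begin{align}
\Big|\tr(T\CC_K)-\int F\beta\,dy\,d\theta\Big|&\le CK^{-M}\|\beta\|_{C^l},\label{eq:test}\\
\|T\|_{\rm tr}+K^{3/2}\|T\|_{\rm HS}+K^3\|T\|&\le C\|\beta\|_{C^l}.\label{eq:norms}
\end{align}
\end{proposition}
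\begin{proof}
Choose a real $r\in C_c^\infty((1,3/2))$ with $\int r(k)k^2dk=1$, and set
\[
q(y,\eta)=\beta(y,\eta/|\eta|)\,r(|\eta|).
\]
Choose real compactly supported cutoffs $\rho(y)$ and $\psi(\eta)$ equal to one near the supports of all such $q$, with $\psi$ supported in $\{1<|\eta|<3/2,\ \eta/|\eta|\in\Gamma\}$.
For $0<h\le1$, let $\Op$ be the semiclassical Weyl quantization, and put $B_h=\psi(hD)\Op(q)\psi(hD)$.
Write $S\equiv S'$ if $\|S-S'\|_{\rm tr}\le Ch^M\|\beta\|_{C^l}$ for some fixed $l$.
The calculus of compactly supported symbols~\cite[Chapters~7 and~9]{DS} gives
\begin{equation}\label{eq:calculus}
\|B_h\|+h^3\|B_h\|_{\rm tr}\le C\|\beta\|_{C^l},\qquad
B_h\equiv\Op(q)\equiv\psi(hD)\rho\Op(q).
\end{equation}

Let $V(s)=e^{-ishP/2}$, $V_0(s)=e^{-ishP_0/2}$ and $\Omega_\tau=V(-\tau)V_0(\tau)$.
Then
\[
(\Omega-\Omega_\tau)\psi(hD)\rho=\frac{ih}2\int_\tau^\infty V(-s)(P-P_0)V_0(s)\psi(hD)\rho\,ds.
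\]
The kernel of $(P-P_0)V_0(s)\psi(hD)\rho$ is compactly supported in $(x,y)$ and is an oscillatory integral with phase $((x-y)\cdot\eta-s|\eta|^2/2)/h$.
Fix $\tau$ so large that $|x-y-s\eta|\ge s/2$ whenever $s\ge\tau$, $|x|\le R$ and $\rho(y)\psi(\eta)\ne0$.
Integration by parts in $\eta$ bounds the kernel by $C_jh^{-5}(h/s)^j$ for every $j$.
Hence $\|(\Omega-\Omega_\tau)\psi(hD)\rho\|=O(h^\infty)$, and~\eqref{eq:calculus} yields
\[
\Omega B_h\Omega^*\equiv\Omega_\tau\Op(q)\Omega_\tau^*
=V(-\tau)\Op\big(q(x-\tau\xi,\xi)\big)V(\tau).
\]

By Egorov's theorem for the fixed time $\tau$~\cite[Chapter~11]{Z}, the right side is $\equiv\sum_{j<M+3}h^j\Op(q_j)$.
Here the $q_j$ are compactly supported and independent of $h$, and $q_0=q\circ\omega^{-1}$.
The remainder is controlled in trace norm, uniformly over the bounded set, because the transport equations have compactly supported solutions and Duhamel's formula involves only the unitary group $V$.
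Since $(2\pi h)^3\tr(a\Op(q_j))=\int aq_j\,dx\,d\xi$ and $\omega$ preserves volume, Lemma~\ref{lem:wave} gives
\begin{equation}\label{eq:expansion}
(2\pi h)^3\tr(\FF_0B_h\FF_0^*\,\FF a\FF^*)
=\int F\beta+\sum_{j=1}^{M+2}h^j\int aq_j+O(h^M\|\beta\|_{C^l}).
\end{equation}

We remove the unknown lower-order terms by Richardson extrapolation.
Choose distinct $\lambda_1,\dots,\lambda_{M+3}\in[3/4,1]$ and real $w_i$ with $\sum_iw_i\lambda_i^j=\delta_{0j}$ for $0\le j\le M+2$.
Set
\[
T=\sum_iw_i(2\pi h_i)^3\FF_0B_{h_i}\FF_0^*,\qquad h_i=\lambda_i/K.
\]
Each $\psi(h_i\,\cdot)$ is supported in $\Sigma_K$, so $T$ acts on $L^2(\Sigma_K)$.
Now~\eqref{eq:test} follows from~\eqref{eq:cov} and~\eqref{eq:expansion}.
The bound~\eqref{eq:norms} follows from~\eqref{eq:calculus} and $\|T\|_{\rm HS}^2\le\|T\|\|T\|_{\rm tr}$.
\end{proof}

\section{Stability of the medium and the source}\label{sec:stability}
Put $b=|da|_g^2$.
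A bounded set $\mathcal A$ of triples is \emph{admissible} if there are an integer $J$ and $\nu>0$ such that all its members satisfy (A), or all its members satisfy (I):
\begin{itemize}
\item[(A)] $\sum_{j\le J}|\nabla^j(da\wedge db)|\ge\nu$ on $\overline B_R$.
\item[(I)] The medium is isotropic, and $|\nabla a(x)|\ge\nu\min(1,\dist(x,Z))$ on $\overline B_R$ for a set $Z$ of at most $J$ points, which may depend on the triple.
\end{itemize}
For a single triple, (A) says that $da\wedge db$ has no zero of infinite order in $\overline B_R$, and (I) holds if the critical points of $c^2\mu$ in $\overline B_R$ are nondegenerate.
These conditions do not restrict the rays.
For \emph{every} medium, (A) holds for an open dense set of strengths positive on $\overline B_R$, and so does (I) if the medium is isotropic (Appendix~\ref{app}).

For two members of $\mathcal A$, define
\[
\dd=\inf_\Psi\big(\|g_1-\Psi^*g_2\|_{C^2}+\|a_1-a_2\circ\Psi\|_{C^2}\big).
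\]
In case (A), $\Psi$ ranges over the diffeomorphisms of $\R^3$ equal to the identity outside $B_{3R}$.
Such changes of variables in~\eqref{eq:pde} do not affect the law of the far field.
In case (I), only $\Psi=\mathrm{id}$ is allowed, so that $\dd$ is comparable to $\|c_1-c_2\|_{C^2}+\|\mu_1-\mu_2\|_{C^2}$.

\begin{theorem}\label{thm:cov}
Let $\mathcal A$ be admissible, let $\Gamma\subset\sphere$ be nonempty and open, and let $0<\varepsilon<1$ and $M\ge1$.
There is $C$ such that, for any two members of $\mathcal A$ and all $K\ge1$,
\[
\dd\le C\big(\|\CC_{1,K}-\CC_{2,K}\|_{L^2(\Sigma_K)\to L^2(\Sigma_K)}+K^{-M}\big)^{1-\varepsilon}.
\]
\end{theorem}

This is a consequence of the following geometric theorem.

\begin{theorem}\label{thm:ray}
Let $\mathcal A$ and $\Gamma$ be as above.
There is $L$ such that, for $0<\varepsilon<1$ and any two members of $\mathcal A$,
\[
\dd\le C_\varepsilon\|F_1-F_2\|_{L^\infty(B_L\times\Gamma)}^{1-\varepsilon}.
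\]
\end{theorem}

We repeatedly use interpolation in the following form.
If a family of functions is bounded in every $C^j$ norm, then a bound $\delta$ in any one Sobolev or supremum norm gives interior bounds $C_{j,\varepsilon}\delta^{1-\varepsilon}$ in every $C^j$ norm.

\begin{proof}[Proof of Theorem~\ref{thm:cov}, assuming Theorem~\ref{thm:ray}]
Apply Theorem~\ref{thm:ray} to a cap $\Gamma'\Subset\Gamma$.
Choose a real $\chi\in C_c^\infty(\R^3\times\Gamma)$ equal to one on $B_L\times\Gamma'$, and regard its support as a subset of $\mathbb M=\mathbb T^3\times\sphere$, with $\mathbb T^3$ a large torus.
By interpolation, for every $s>0$ and $0<\varepsilon<1$,
\begin{equation}\label{eq:weak}
\dd\le C_{s,\varepsilon}\|\chi(F_1-F_2)\|_{H^{-s}(\mathbb M)}^{1-\varepsilon}.
\end{equation}
Apply Proposition~\ref{prop:test} to $\beta=\chi e$, where $\|e\|_{H^{l+3}(\mathbb M)}\le1$.
Then $\|\beta\|_{C^l}\le C$, and
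\[
\Big|\int\chi(F_1-F_2)e\Big|\le C\big(\|\CC_{1,K}-\CC_{2,K}\|+K^{-M}\big).
\]
Now use~\eqref{eq:weak} with $s=l+3$.
\end{proof}

In proving Theorem~\ref{thm:ray}, we may assume that $\Gamma$ is a cap smaller than a hemisphere.
We denote its center by $\theta_0$.

\subsection{Anisotropic media}
On the space of $(y,\eta)$, write
\[
\mathcal D=\eta\cdot\partial_y,\qquad
\{G,G'\}=\partial_\eta G\cdot\partial_yG'-\partial_yG\cdot\partial_\eta G'.
\]
The next formula expresses the metric in ray coordinates through four derivatives of the brightness.

\begin{proposition}\label{prop:formula}
Set $G=\{\mathcal DF,F\}$, $(\vartheta_1,\vartheta_2,\vartheta_3)=(\eta\cdot dy,\,dF,\,dG)$, and
\[
\mathbf G=\begin{pmatrix}
|\eta|^2&\mathcal DF&\mathcal DG\\
\mathcal DF&G&\{\mathcal DF,G\}\\
\mathcal DG&\{\mathcal DF,G\}&\{\mathcal DG,G\}
\end{pmatrix}.
\]
Then
\begin{equation}\label{eq:formula}
(\det\mathbf G)\,E^*g=\sum_{i,j}(\operatorname{adj}\mathbf G)_{ij}\,\vartheta_i\otimes\vartheta_j.
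\end{equation}
Under \textup{(A)}, $\det\mathbf G$ has no zero of infinite order in $E^{-1}(\overline B_R)$.
\end{proposition}
\begin{proof}
The map $\omega$ preserves Poisson brackets and $\mathcal D=\{\frac12|\eta|^2,\cdot\}$.
Hence, for functions $\phi,\phi'$ on $\R^3$,
\[
\mathcal D(\phi\circ E)=\langle\xi,d\phi\rangle_g\circ\omega,\qquad
\{\mathcal D(\phi\circ E),\phi'\circ E\}=\langle d\phi,d\phi'\rangle_g\circ E.
\]
In particular, $G=b\circ E$.
At $(x,\xi)=\omega(y,\eta)$, the forms $\vartheta_i$ are therefore the pullbacks by $E$ of the covectors $\xi,da,db$, and $\mathbf G$ is the Gram matrix of these covectors.
For any basis of covectors, the matrix of $g$ in that basis is the inverse Gram matrix.
Multiplying by the Gram determinant gives a polynomial identity valid for any three covectors, and this is~\eqref{eq:formula}.

Finally, $\det\mathbf G=|\xi\wedge da\wedge db|_g^2\circ\omega$.
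If this vanishes to infinite order, so do the $\xi$-derivatives of $\xi\wedge da\wedge db$, which are the components of $da\wedge db$.
\end{proof}

It remains to divide by $\det\mathbf G$ and to pass from ray coordinates to a global diffeomorphism.
We do this along sequences.
Given positive numbers $\delta_n\to0$, call a sequence of smooth functions or tensors \emph{negligible} if it is locally bounded in every $C^j$ norm and is locally $O(\delta_n^t)$ for every $t<1$.
By interpolation, derivatives of a negligible sequence are negligible.

\begin{lemma}\label{lem:division}
Let $D_n\to D$ in $C^\infty$ near a point $p$ at which $D$ does not vanish to infinite order.
If $\kappa_n$ is bounded in $C^\infty$ and $D_n\kappa_n$ is negligible near $p$, then $\kappa_n$ is negligible near $p$.
\end{lemma}
\begin{proof}
There is $j_0$ such that, for $p'$ near $p$ and $n$ large, some derivative of $D_n$ of order at most $j_0$ is bounded away from zero at $p'$.
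Let $M>j_0$, and let $\Pi_1,\Pi_2$ be the Taylor polynomials of degree $M-1$ of $D_n(p'+\rho\,\cdot)$ and $\kappa_n(p'+\rho\,\cdot)$, for small $\rho>0$.
In the supremum norm on the unit ball, $\|\Pi_1\|\ge c_M\rho^{j_0}$.
Also $\|\Pi_1\|\|\Pi_2\|\le C_M\|\Pi_1\Pi_2\|$, by compactness, since a product of nonzero polynomials is nonzero.
Hence
\[
|\kappa_n(p')|\le\|\Pi_2\|\le C_M\rho^{-j_0}\big(\sup|D_n\kappa_n|+\rho^M\big).
\]
Take $\rho=\delta_n^{1/M}$ with $M$ arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ray} in case \textup{(A)}]
Choose $o=\ell\theta_0$ with $\ell>3R$ so large that every half-line from $o$ meeting $\overline B_{2R}$ has its direction in $-\Gamma$.
Choose $\tau$ such that every segment from $o$ to a point of $B_{2\ell}$ has $g$-length at most $\tau-1$, for all members of $\mathcal A$.
Set $L=\ell+\tau$ and $\mathcal P=\{(y,\eta):|y|<L,\ \eta/|\eta|\in\Gamma\}$.

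Suppose that the estimate fails for some $\varepsilon$.
Then there are pairs $(g_{i,n},a_{i,n})$, $i=1,2$, and $\delta_n>0$ with
\begin{equation}\label{eq:contra}
\|F_{1,n}-F_{2,n}\|_{L^\infty(\mathcal P)}\le\delta_n,\qquad \dd_n>n\delta_n^{1-\varepsilon}.
\end{equation}
Since $\dd_n$ is bounded, $\delta_n\to0$.
Along a subsequence, $(g_{i,n},a_{i,n})$ converges in $C^\infty$ to a pair $(g_i,a_i)$ satisfying (A).
Then $E_{i,n}\to E_i$ locally in $C^\infty$.

\smallskip
\emph{Step 1: the tensors $\kappa_n=E_{1,n}^*g_{1,n}-E_{2,n}^*g_{2,n}$ are negligible on $\mathcal P$.}
Both $\det\mathbf G$ and the right side of~\eqref{eq:formula} are polynomials in $\eta$ and the derivatives of $F$.
Hence $(\det\mathbf G_{i,n})\kappa_n$ is negligible for $i=1,2$.
By Proposition~\ref{prop:formula} and Lemma~\ref{lem:division}, $\kappa_n$ is negligible near every point of $\mathcal P$ in the closed set
\[
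\mathcal Q=E_1^{-1}(\overline B_R)\cup E_2^{-1}(\overline B_R).
\]
Let $p=(y,\eta)\in\mathcal P\setminus\mathcal Q$, and put $p_s=(y+s\eta,\eta)$.
If $p_s\notin\mathcal Q$ for all $s\ge0$, then the half-line $y+[0,\infty)\eta$ misses $\overline B_R$, and $\kappa_n=0$ near $p$.

Otherwise, let $s_0>0$ be least with $p_{s_0}\in\mathcal Q$.
The half-line $y+[s_0,\infty)\eta$ meets $\overline B_R$, so $p_{s_0}\in\mathcal P$ by the convexity of $B_L$.
Choose $0<s_1<s_0$ such that $\kappa_n$ is negligible near $p_{s_1}$.
For $p'$ near $p$ and $n$ large, the geodesics $s\mapsto E_{i,n}(p'_s)$, $0\le s\le s_1$, stay outside $\overline B_R$ and are therefore affine.
So the pullback of $\kappa_n$ by $p'\mapsto p'_s$ is a polynomial of degree at most two in $s$.
It is negligible for three values of $s$ near $s_1$, and hence for $s=0$.

\smallskip
\emph{Step 2: approximate isometries.}
Consider sequences of maps $\Psi_n$ from a fixed open subset of $\R^3$ to $\R^3$, defined for large $n$ and locally bounded in $C^\infty$, such that
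\begin{equation}\label{eq:approx}
\Psi_n^*g_{2,n}-g_{1,n}\quad\hbox{and}\quad a_{2,n}\circ\Psi_n-a_{1,n}\quad\hbox{are negligible.}
\end{equation}
Two such sequences define the same \emph{germ} at $x$ if their difference is negligible near $x$.
Let $\mathcal G$ be the set of all germs, with the topology in which the germs of one sequence over an open set form an open set.
The projection $\mathcal G\to\R^3$ is a local homeomorphism.

Let $\Gamma^k_{ij}[g]$ denote the Christoffel symbols.
Their transformation law and~\eqref{eq:approx} show that
\[
\partial_i\partial_j\Psi_n^k-\Gamma^r_{ij}[g_{1,n}]\,\partial_r\Psi_n^k
+\Gamma^k_{rs}[g_{2,n}](\Psi_n)\,\partial_i\Psi_n^r\,\partial_j\Psi_n^s
\]
is negligible, with summation over $r,s$.
By Gronwall's inequality along segments, two such sequences on a ball that have the same germ at one point have the same germ at every point.
Thus $\mathcal G$ is a Hausdorff manifold.
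We give it the pullback of $g_1$.

Next we construct a continuous lift $\iota:\mathcal P\to\mathcal G$ of $E_1$.
Fix $p\in\mathcal P$, and choose a linear map $w:\R^6\to\R^3$ such that $(E_1,w)$ is a coordinate system at $p$.
For large $n$, $(x,w)=(E_{1,n},w)$ is a coordinate system on a fixed product of balls, with uniform bounds.
In these coordinates,
\[
\kappa_n(\partial_w,\cdot)=-g_{2,n}(\partial_wE_{2,n},\,dE_{2,n}\,\cdot).
\]
Since $dE_2$ is onto, Step~1 shows that $\partial_wE_{2,n}$ is negligible.
Put $\Psi_n(x)=E_{2,n}(x,w(p))$.
Restricting $\kappa_n$ and $F_{1,n}-F_{2,n}$ to $\{w=w(p)\}$ gives~\eqref{eq:approx}.
Moreover, $E_{2,n}-\Psi_n\circ E_{1,n}$ is negligible near $p$.
This property determines the germ of $(\Psi_n)$ at $E_1(p)$, which we call $\iota(p)$.
The same sequence serves for all points near $p$, so $\iota$ is continuous.

\smallskip
\emph{Step 3: gluing.}
We adapt the classical continuation argument for local isometries~\cite[Chapter~VI]{KN}.
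The identity map defines a section of $\mathcal G$ outside $\overline B_{2R}$.
Let $\tilde o$ be its germ at $o$.
Every $g_1$-geodesic from $o$ of length less than $\tau$ lifts to a geodesic of $\mathcal G$ from $\tilde o$.
Indeed, if its direction is $-\theta$ with $\theta\in\Gamma$, the lift is $s\mapsto\iota(o-s\theta,\theta)$.
Otherwise the geodesic misses $\overline B_{2R}$, and the identity section lifts it.

So the exponential map of $\mathcal G$ at $\tilde o$ is defined on the ball of radius $\tau$.
The proof of the Hopf--Rinow theorem shows that every point at distance less than $\tau$ from $\tilde o$ is reached by a minimizing geodesic.
Closed balls about $\tilde o$ of radius less than $\tau$ are therefore compact, and \emph{every} path from $o$ of length less than $\tau$ lifts.
Lifting the straight segments from $o$ gives a section of $\mathcal G$ over $B_{2\ell}$, which is continuous by the homotopy lifting property of local homeomorphisms between Hausdorff spaces.
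This section agrees with the identity section near $o$, and hence on the connected set $B_{2\ell}\setminus\overline B_{2R}$.

Represent the section on finitely many balls in $B_{3R}$ covering $\overline B_{2R}$, and by the identity outside $\overline B_{2R}$.
The representatives differ negligibly on overlaps.
Combining them with a partition of unity gives maps $\Psi_n:\R^3\to\R^3$ that satisfy~\eqref{eq:approx} and equal the identity outside $B_{3R}$.
For large $n$ they are proper local diffeomorphisms of $\R^3$, hence diffeomorphisms.
Thus $\dd_n=O(\delta_n^{1-\varepsilon})$, contradicting~\eqref{eq:contra}.
\end{proof}

\subsection{Isotropic media}
Under (I), the form $da\wedge db$ may vanish identically, as it does when $c$ and $\mu$ are radial.
Formula~\eqref{eq:formula} is then empty, and we use the Hessian of $a$ instead.
Write $g_i=e^{2\varphi_i}dx^2$, and let $H_i$ be the Hessian of $a_i$ with respect to $g_i$.
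Set
\[
\varphi=\varphi_1-\varphi_2,\qquad \alpha=a_1-a_2,\qquad H=H_1-H_2.
\]
The symbol $j^2$ denotes the collection of all derivatives of order at most two.

\begin{lemma}\label{lem:finite}
At every point,
\[
|\nabla^3\alpha|+|\nabla a_1|\,|\nabla^3\varphi|\le C\big(|j^2H|+|j^2\varphi|+|j^2\alpha|\big).
\]
\end{lemma}
\begin{proof}
With $\mathsf B(v,w)=v\otimes w+w\otimes v-(v\cdot w)I$, we have $H_i=\nabla^2a_i-\mathsf B(\nabla\varphi_i,\nabla a_i)$.
Therefore
\[
H=\nabla^2\alpha-\mathsf B(\nabla\varphi,\nabla a_1)-\mathsf B(\nabla\varphi_2,\nabla\alpha).
\]
One differentiation gives the bound for $\nabla^3\alpha$.
In $\partial_l(\partial_kH_{ij}-\partial_iH_{kj})$, the fourth derivatives of $\alpha$ cancel.
Up to terms already bounded, and with $w=\nabla a_1$, what remains is
\begin{equation}\label{eq:symbol}
w_k\varphi_{lij}-w_i\varphi_{lkj}+\delta_{ij}\sum_rw_r\varphi_{lkr}-\delta_{kj}\sum_rw_r\varphi_{lir}.
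\end{equation}
By homogeneity and rotation invariance, it suffices to show that, for $w=(0,0,1)$, a symmetric tensor $\varphi_{lij}$ annihilating~\eqref{eq:symbol} is zero.
Taking $k=3$ and $i,j\le2$ gives $\varphi_{lij}=-\delta_{ij}\varphi_{l33}$.
Taking $\{i,k\}=\{1,2\}$ and $j=i$ gives $\varphi_{lk3}=0$.
Thus $\varphi_{lij}=\lambda_lD_{ij}$ with $D=\operatorname{diag}(-1,-1,1)$.
For $i\ne l$, symmetry gives $\lambda_lD_{ii}=\lambda_iD_{li}=0$, so $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ray} in case \textup{(I)}]
Fix $x_*\in\overline B_{2R}$.
We bound $j^2\varphi$ and $j^2\alpha$ at $x_*$.
All constants below are uniform in $x_*$ and in the two triples.

\smallskip
\emph{Step 1: a narrowing pencil of rays.}
Let $\gamma:[0,t_*]\to\R^3$ be a shortest unit-speed $g_1$-geodesic from the plane $\{x\cdot\theta_0=2R+2\}$ to $x_*$.
Then $\dot\gamma(0)=-\theta_0$ and $2\le t_*\le t_0$ for a constant $t_0$.
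Extend $\gamma$ in both directions, complete $\dot\gamma$ to a parallel orthonormal frame by $e_1,e_2$, and set
\[
\Theta(t,z)=\gamma(t)+z_1e_1(t)+z_2e_2(t).
\]
For a fixed $r_0>0$, this is a local diffeomorphism with uniform bounds on the tube $[-1,t_*+1]\times\{|z|\le2r_0\}$.
In these coordinates, geodesics that are graphs over $t$ are the integral curves of a vector field
\[
\mathcal L=\partial_t+z'\cdot\partial_z+\mathsf G(t,z,z')\cdot\partial_{z'},\qquad \mathsf G(t,0,0)=0.
\]
Choose $C_1\ge1$ with $|\mathsf G|\le C_1\max(|z|,|z'|)$ for $|z|,|z'|\le r_0$.
For a small fixed $r<r_0$, let
\[
\mathcal O=\{\zeta=(t,z,z'):\ 0\le t\le t_*,\ \max(|z|,|z'|)\le re^{-C_1t}\}.
\]
By Gronwall's inequality, an integral curve of $\mathcal L$ followed backward from a point of $\mathcal O$ stays in $\mathcal O$ down to $t=0$.

Each $\zeta\in\mathcal O$ determines the $g_1$-unit vector $v(\zeta)$ at $\Theta(t,z)$ in the direction of $d\Theta(1,z')$.
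Following its geodesic back to the plane, we find $(y,\theta)$, depending smoothly on $\zeta$ with uniform bounds, such that
\[
S_1(\zeta):=(\Theta(t,z),v(\zeta))=(\gamma^1_{y,\theta}(0),\dot\gamma^1_{y,\theta}(0)).
\]
Here the superscript indicates the medium.
For the same $(y,\theta)$, put
\[
S_2(\zeta)=(\gamma^2_{y,\theta}(0),\dot\gamma^2_{y,\theta}(0)),\qquad S=S_2-S_1\in\R^6.
\]
If $r$ is small and $L$ is large, $(y,\theta)$ stays in a fixed compact subset of $B_L\times\Gamma$.
Let $\delta$ be the $C^4$ norm of $F_1-F_2$ on that set.
By interpolation, it suffices to prove the estimate in terms of $\delta$.
Define
\[
\mathbf w=\big(j_\zeta^2S,\ (j^2\varphi)\circ\Theta,\ (j^2\alpha)\circ\Theta\big),\qquad
\Lambda(t)=\sup\{|\mathbf w(s,z,z')|:(s,z,z')\in\mathcal O,\ s\le t\}.
\]
For $t\le1$ the rays have not reached $\overline B_{2R}$, so $\mathbf w=0$ there.

\smallskip
\emph{Step 2: a closed differential inequality.}
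The geodesic vector fields are
\[
\mathcal V_i(x,v)=\big(v,\ |v|^2\nabla\varphi_i-2(\nabla\varphi_i\cdot v)v\big).
\]
Along $\mathcal L$, the direction $\theta$ is constant and $y$ moves with velocity $-\varsigma\theta$, where $\varsigma=|d\Theta(1,z')|_{g_1}$.
Hence $\mathcal LS_i=\varsigma\mathcal V_i(S_i)$ for $i=1,2$.
Subtracting, we get
\[
\mathcal LS=Q_1S+Q_2\,(\nabla\varphi)\circ\Theta,
\]
where the matrices $Q_1,Q_2$ are bounded with all derivatives.
Differentiate this at most twice in $\zeta$.
The commutators with $\mathcal L$ have order at most two, so
\begin{equation}\label{eq:transport}
|\mathcal L\mathbf w|\le C\big(|\mathbf w|+|\nabla^3\varphi|\circ\Theta+|\nabla^3\alpha|\circ\Theta\big).
\end{equation}

Regard $H_i$ as the function $(x,v)\mapsto H_i(x)(v,v)$.
Differentiating $a_i\circ\gamma^i_{y,\theta}$ twice gives $(\theta\cdot\partial_y)^2F_i=H_i(S_i)$.
Therefore
\[
H(S_1)=(\theta\cdot\partial_y)^2(F_1-F_2)+H_2(S_2)-H_2(S_1).
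\]
The last difference is $Q_3S$ with $Q_3$ bounded with all derivatives, and so
\begin{equation}\label{eq:direction}
|j^2_\zeta(H(S_1))|\le C(\delta+\Lambda(t)).
\end{equation}
Fix six points $z'_1,\dots,z'_6$ in the disk of radius $re^{-C_1t_0}$ that lie on no common conic.
If $(t,z,z')\in\mathcal O$, then every $(t,z,z_i')$ is in $\mathcal O$.
A quadratic form is a linear combination of its values at the six vectors $v(t,z,z_i')$, with coefficients that are smooth and uniformly bounded in $(t,z)$.
Thus~\eqref{eq:direction} gives
\begin{equation}\label{eq:hessian}
|j^2H|(\Theta(t,z))\le C(\delta+\Lambda(t)).
\end{equation}

Let $Z$ be the set in (I) for $a_1$, and let $\mathcal T$ be the set of $t$-coordinates of the points of $\Theta^{-1}(Z)$ in the full tube.
Since $\Theta$ is invertible on balls of a fixed radius, $\#\mathcal T\le C$, and on $\mathcal O$
\[
\lambda(t):=\min(1,\dist(t,\mathcal T))\le C\min(1,\dist(\Theta(t,z),Z)).
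\]
Inside $\overline B_R$ we use (I), Lemma~\ref{lem:finite} and~\eqref{eq:hessian} to bound $\nabla^3\varphi$.
Outside $\overline B_R$ it vanishes.
The same lemma bounds $\nabla^3\alpha$ everywhere.
Integrating~\eqref{eq:transport} along $\mathcal L$, we obtain
\begin{equation}\label{eq:volterra}
\Lambda(t)\le\Lambda(t')+C\int_{t'}^t\frac{\delta+\Lambda(s)}{\lambda(s)}\,ds
\end{equation}
on every interval $[t',t]\subset[0,t_*]\setminus\mathcal T$.

\smallskip
\emph{Step 3: crossing the critical points.}
Extend $\mathbf w$ by zero to $t<0$.
Let $0<\rho<1$ and let $M\ge1$ be an integer.
The $M$-th backward difference of $\mathbf w$ in $t$, with step $\rho$ and $(z,z')$ fixed, is $O(\rho^M)$.
It is defined on $\mathcal O$ because the sections of $\mathcal O$ shrink as $t$ grows.
Hence
\begin{equation}\label{eq:jump}
\Lambda(\min(t+\rho,t_*))\le C_M(\Lambda(t)+\rho^M).
\end{equation}
The times within distance $\rho$ of $\mathcal T$ are crossed by a bounded number of applications of~\eqref{eq:jump}.
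On the remaining intervals, $\int ds/\lambda(s)\le C(1+|\log\rho|)$, and we apply Gronwall's inequality to~\eqref{eq:volterra}.
Since $\Lambda(0)=0$, this gives
\[
\Lambda(t_*)\le C_M\rho^{-C_0}(\delta+\rho^M),
\]
where $C_0$ does not depend on $M$.
If $0<\delta<1$, take $M>C_0/\varepsilon$ and $\rho=\delta^{1/M}$ to get $\Lambda(t_*)\le C\delta^{1-\varepsilon}$.
If $\delta=0$, let $\rho\to0$; the case $\delta\ge1$ is trivial.
Since $x_*=\Theta(t_*,0)$, and $\varphi,\alpha$ vanish outside $\overline B_{2R}$, the theorem follows.
\end{proof}

\section{Reconstruction and sampling}\label{sec:sampling}
\subsection{Reconstruction from finitely many experiments}
Suppose that we observe
\[
Y_n=X_n+\sigma\dot W_n'\quad\hbox{on }\Sigma_K,\qquad n=1,\dots,N.
\]
The $X_n$ are independent copies of $X$, and the noise level $\sigma\ge0$ is fixed and known.
The $W_n'$ are circular complex white noises with $\E|\langle\dot W_n',\psi\rangle|^2=\|\psi\|^2$, independent of each other and of the sources.

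\begin{theorem}\label{thm:sampling}
Let $\mathcal A,\Gamma,\varepsilon,M$ be as in Theorem~\ref{thm:cov}, and let $Q>0$.
For all $K\ge1$ and $N\ge1$, there is an estimator $(\widehat g,\widehat a)$ based on $Y_1,\dots,Y_N$ whose distance $\dd$ to the true pair satisfies
\[
\E\,\dd^2\le C\Big(\frac1{NK^3}+K^{-2M}\Big)^{1-\varepsilon}
\]
for every member of $\mathcal A$ and every mean with $\|f\|_{L^2}\le Q$.
The constant $C$ is independent of $K$ and $N$.
In particular, for a single experiment, $\dd\to0$ almost surely along $K=2^j$.
\end{theorem}
\begin{proof}
For a self-adjoint trace class operator $T$ with eigenpairs $(t_j,\psi_j)$, put
\[
\mathsf Q_T(Y)=\sum_jt_j\big(|\langle Y,\psi_j\rangle|^2-\sigma^2\big).
\]
Its mean is $\tr(T\CC_K)+\langle T\E Y,\E Y\rangle$.
By~\eqref{eq:cov}, the real and imaginary parts of the $\langle Y,\psi_j\rangle$ form a Gaussian sequence whose covariance matrix has norm at most $\|a\|_\infty+\sigma^2$ on $\ell^2$.
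The variance formula for Gaussian quadratic forms gives
\[
\operatorname{Var}\mathsf Q_T(Y)\le C\big(\|T\|_{\rm HS}^2+\|T\|^2\|\E Y\|^2\big).
\]
Take $T=T_K(\beta)$ from Proposition~\ref{prop:test}.
If $N=1$, let $\mathsf S(\beta)=\mathsf Q_T(Y_1)$.
If $N\ge2$, let $\mathsf S(\beta)$ be the average of $\mathsf Q_T$ over the $\lfloor N/2\rfloor$ independent centered fields $(Y_{2n}-Y_{2n-1})/\sqrt2$.
In both cases, \eqref{eq:test} and~\eqref{eq:norms} give
\[
\E\Big|\mathsf S(\beta)-\int F\beta\Big|^2\le C\delta^2\|\beta\|_{C^l}^2,\qquad
\delta^2=\frac1{NK^3}+K^{-2M}.
\]

Let $\chi$ and $\mathbb M$ be as in~\eqref{eq:weak}.
Let $(e_j)$ be a real orthonormal basis of Laplace eigenfunctions on $\mathbb M$, with eigenvalues $\lambda_j\ge0$.
Since $\dim\mathbb M=5$, we have $\|\chi e_j\|_{C^l}^2\le C(1+\lambda_j)^{l+3}$ and $\sum_j(1+\lambda_j)^{-3}<\infty$.
With $s=l+6$, the series $\widetilde F=\sum_j\mathsf S(\chi e_j)e_j$ therefore satisfies
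\[
\E\|\widetilde F-\chi F\|_{H^{-s}}^2\le C\delta^2.
\]
Fix a sequence that is dense in $\mathcal A$ for the $C^\infty$ topology.
Choose its first member whose brightness $\widehat F$ minimizes $\|\widetilde F-\chi\widehat F\|_{H^{-s}}$ up to an error $\delta$.
This choice is measurable, and
\[
\|\chi(\widehat F-F)\|_{H^{-s}}\le2\|\widetilde F-\chi F\|_{H^{-s}}+\delta.
\]
The bound follows from~\eqref{eq:weak} and Jensen's inequality.
For $N=1$ it is summable over $K=2^j$, which proves the last assertion.
\end{proof}

\subsection{Optimality of the rate}
\begin{proposition}\label{prop:lower}
Let $\sigma>0$ and $f=0$.
Suppose that the medium is known and that $\mu=(1+t)\mu_0$, where $\mu_0\not\equiv0$ is known and only $t\in[0,1]$ is unknown.
Even if $Y_1,\dots,Y_N$ are observed on the whole ball $\{|\xi|<2K\}$, every estimator $\widehat t$ satisfies
\[
\sup_t\E|\widehat t-t|^2\ge\frac{c_0}{NK^3},
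\]
with $c_0>0$ independent of $K$ and $N$.
\end{proposition}
\begin{proof}
Regard $L^2(B_{2K})$ as a real Hilbert space, and let $\lambda_j$ be the eigenvalues of the covariance of $X$ for $t=0$.
Put $a_0=\mu_0/m$.
As in~\cite[Lemma~4.4]{QXZ}, Nash's bound $Cs^{-3/2}$ for the kernel of $e^{-sP}$ gives
\[
\sum_j\lambda_j=\tr\big(\sqrt{a_0}\,\mathbf1_{[0,4K^2]}(P)\sqrt{a_0}\big)
\le e^4\tr\big(\sqrt{a_0}\,e^{-P/K^2}\sqrt{a_0}\big)\le CK^3.
\]
In the eigenbasis, the coordinates of $Y_n$ are independent centered Gaussian variables with variances $(1+t)\lambda_j+\sigma^2/2$.
With $x_j=t\lambda_j/(\lambda_j+\sigma^2/2)$, the Kullback--Leibler divergence between the laws at $t$ and at $0$ is
\[
\frac N2\sum_j\big(x_j-\log(1+x_j)\big)\le\frac N4\sum_jx_j^2\le\frac{Nt^2}{2\sigma^2}\sum_j\lambda_j\le CNK^3t^2.
\]
For $t=(NK^3)^{-1/2}$ it is bounded by $C$.
Every test between the two laws then errs with probability at least $e^{-C}/4$ under one of them~\cite[Theorem~2.2]{T}, and the claim follows.
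\end{proof}

If $\mu_0$ satisfies (A) or (I), this one-parameter family is admissible.
Since $\dd$ controls the error in $\sup a$, the rate in Theorem~\ref{thm:sampling} is optimal up to $\varepsilon$ whenever $\sigma>0$ and $N$ is at most a power of $K$.

\section{Conclusion}\label{sec:conclusion}
For a white-noise source of generic smooth strength, the far field in any open aperture determines the travel-time metric and the normalized strength with almost Lipschitz stability.
No condition on the rays is needed, and one experiment suffices.
Compared with estimating one scalar in a known medium from all directions, the loss in the exponent of the convergence rate is arbitrarily small.
The method uses correlations between different frequencies and requires sources throughout the inhomogeneity.
It does not cover sources that are stationary in time or confined to a small part of the medium.

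\appendix
\section{The hypotheses on the strength}\label{app}
\subsection{Genericity}
Fix the medium, and consider strengths that are positive on $\overline B_R$.
Morse functions on $\overline B_R$ form an open dense set in the $C^\infty$ topology, which settles (I).

Condition (A) with $J=2$ and some $\nu>0$ is clearly open.
For density, by Thom's jet transversality theorem, it suffices to show that the jets of $a$ with $j^2(da\wedge db)=0$ lie in finitely many submanifolds of codimension at least four.
In this paragraph, derivatives are covariant.
Suppose first that $da\ne0$.
The vanishing of $da\wedge db=2\,da\wedge\nabla^2a(\nabla a,\cdot)$ imposes two independent conditions on $\nabla^2a$.
The derivative of this form along $\nabla a$ is $da\wedge\nabla^2b(\nabla a,\cdot)$, with top-order part $2\,da\wedge\nabla^3a(\nabla a,\nabla a,\cdot)$.
Its vanishing imposes two further conditions.
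Suppose next that $da=0$, which is three conditions, and let $H$ be the Hessian.
In normal coordinates, the quadratic part of $da\wedge db$ is $2Hx\wedge H^2x$.
It vanishes identically only if $H$ is singular or scalar, which is at least one more condition.

\subsection{Some hypothesis is needed}
Theorem~\ref{thm:ray} fails if $a$ may be constant on an open set, even for $\Gamma=\sphere$.
We use the classical ambiguity of low-velocity layers~\cite{GM}.
For a radial speed, put $|x|=e^s$ and $w=|x|/c$, so that $g=w(s)^2(ds^2+d\theta^2)$.
Take $s_1<s_2<s_3<\log R$, and choose $c$ so that $w=2$ on $[s_1,s_2]$ and $w(s_3)=1$.
Define two speeds by adding to $w$ two different translates of one nonnegative bump, both supported in $(s_1,s_2)$.
A ray from outside that enters this shell has angular momentum $\lambda\le1$.
It crosses the shell with travel time and angular displacement
\[
\int_{s_1}^{s_2}\frac{w^2\,ds}{\sqrt{w^2-\lambda^2}},\qquad
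\int_{s_1}^{s_2}\frac{\lambda\,ds}{\sqrt{w^2-\lambda^2}},
\]
and these are the same for the two speeds.
If $a_1=a_2$ is constant on the shell, then $F_1=F_2$ everywhere, although $c_1\ne c_2$.

\end{document}
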